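\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dist}{\mathrm{dist}}
\title{Symplectic sums and Chern numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, in every dimension, Chern numbers classify closed symplectic
manifolds up to deformation and symplectic cutting and pasting: the group
defined by the symplectic sum relation is the complex cobordism group. In
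particular every symplectic manifold is equivalent to a projective one.
\end{abstract}

\maketitle

\section{Introduction}

Donaldson's theorem \cite{D1} supplies every closed symplectic manifold with
submanifolds resembling the hyperplane sections of a projective variety. One
of the hopes it raised was to understand how far symplectic manifolds are
from projective ones. They can be very far: the symplectic sum \cite{Go,MW}
already produces examples with arbitrary finitely presented fundamental
group. It is then natural to ask what remains of the difference when the sum
itself is allowed as a move. Auroux raised this question for 4-manifolds
\cite{A3}. Using Lefschetz pencils \cite{D2} and presentations of mapping
class groups, he showed that integral symplectic 4-manifolds with the same
characteristic numbers become symplectomorphic after blow-ups and sums with
projective surfaces \cite{A4}. We know of no result of this kind in higher
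dimensions.

In algebraic geometry the sum corresponds to a degeneration into two smooth
components meeting transversely. Levine and Pandharipande \cite{LP},
building on the work of Levine and Morel \cite{LM}, proved that projective
manifolds modulo such degenerations form the complex cobordism ring. The
algebraic proof projects a variety onto a hypersurface and resolves the
singularities of the image. This step has no known symplectic counterpart;
one cannot even guarantee that different sheets of the image meet positively
(compare the negative nodes in \cite{AK1}).

The purpose of this paper is to show that the conclusion nevertheless holds
for symplectic manifolds of all dimensions (Theorems 1 and 2 in \S 2). The
analytic ingredient (\S 3) is that the union of an arbitrary symplectic
hypersurface with a Donaldson hypersurface can be smoothed to another
Donaldson hypersurface. We obtain it by treating transversality as the
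avoidance of a set of large codimension in a jet bundle, following Auroux
\cite{A2}. This result replaces linear equivalence, and leads to an
intersection calculus with values in the group of symplectic manifolds modulo
projective ones (\S 4). Two computations in this calculus then show that the
group is both annihilated by $n!$ and divisible, hence zero (\S 5). The first
is modelled on the Riemann--Roch theorem without denominators
\cite[\S 15.3]{Fu}, and the second on Quillen's use of cyclic powers
\cite{Q}.

\section{Overview of the sum construction}

From now on the {\em dimension} of a manifold is half of its real dimension,
and a hypersurface has real codimension 2. Symplectic manifolds are closed
unless we say otherwise, and may be disconnected. We write $X\simeq X'$ if
$X$ and $X'$ are deformation equivalent, i.e.\ if after a diffeomorphism
their forms are joined by a path of symplectic forms. The symplectic forms
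taming a given almost-complex structure form a convex set, so they all lie in
one deformation class. In particular a projective manifold has a well-defined
deformation class.

By a {\em bundle of varieties} we mean a bundle $Y=\cP\times_GF$ with
projection $\pi$ to a symplectic manifold $(B,\omega)$. Here $G$ is a product
of unitary groups, $\cP$ is a principal bundle, and $F$ is a projective
manifold on which $G$ acts holomorphically, with an equivariant very ample
line bundle. An almost-complex structure on $Y$ is {\em fibred} if it is the
given one on the fibers and $\pi$ is holomorphic for a tame structure on $B$.
If $\theta$ is the coupling form of a connection, then
$\pi^*\omega+\delta\theta$ tames a given fibred structure for all small
$\delta>0$. Since the fibred structures form a connected family, this gives
$Y$ a deformation class, which depends only on $F$, on $\cP$ and on the
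deformation class of $B$. We call a vector bundle over $Y$ {\em equivariant}
if it is associated to a $G$-equivariant holomorphic bundle over $F$. After
enlarging $G$, this includes any given bundle pulled back from $B$.

Let $X_1$ and $X_2$ contain the same symplectic manifold $C$ as a
hypersurface, and fix a trivialization of the product $\nu_1\otimes\nu_2$ of
the normal bundles. The sum $X_1\#_CX_2$ of \cite{Go,MW} comes with a
collapsing map $\kappa$ to $X_1\cup_CX_2$. We denote by $P_C$ the bundle of
varieties $\PP(\nu_1\oplus\C)$ over $C$.

\begin{definition}
The abelian group $\cS_n$ is generated by the deformation classes of
symplectic manifolds of dimension $n$, subject to the relations
\begin{equation}\label{rel}
[X_1\#_CX_2]=[X_1]+[X_2]-[P_C].
\end{equation}
The group $\cS_{n,r}$ is defined in the same way from pairs $(X,V)$, where
$V$ is a topological complex vector bundle of rank $r$. In \eqref{rel} the
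four bundles are then required to be pulled back from one bundle over
$X_1\cup_CX_2$. We also allow $V$ to be a list of bundles and $r$ the list of
their ranks.
\end{definition}

The case $C=\emptyset$ says that disjoint union is addition. The equality
$[X]=[X']$ means that, for some symplectic manifold $M$, one can pass from
$X\sqcup M$ to $X'\sqcup M$ by deformations and by finitely many moves
$X_1\sqcup X_2\leftrightarrow(X_1\#_CX_2)\sqcup P_C$. Our results are the
following.

\begin{theorem}
Two symplectic manifolds of dimension $n$ have the same class in $\cS_n$ if
and only if they have the same Chern numbers. The resulting map from $\cS_n$
to the complex cobordism group $MU_{2n}$ is an isomorphism.
\end{theorem}

\begin{theorem}
Let $r$ be a positive integer. Two pairs $(X,V)$ and $(X',V')$ have the same
class in $\cS_{n,r}$ if and only if they have the same mixed Chern numbers
$c_I(TX)\,c_{I'}(V)[X]$.
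\end{theorem}

Thus a deformation invariant with values in any abelian group which satisfies
\eqref{rel} depends only on the Chern numbers. By Milnor's theorem that every
class in $MU_{2n}$ has a projective representative (possibly disconnected),
every symplectic manifold is equivalent to a projective one. Theorem 2
applies in particular to integral symplectic manifolds with their prequantum
line bundles.

We shall recognize sums by means of the following notion.

\begin{definition}
A {\em degeneration} is a symplectic manifold $(\X,\Omega)$, not necessarily
closed, with a tame almost-complex structure $J$ and sections $s_1,s_2$ of
two dual line bundles. We require that the $s_i$ vanish transversely along
closed hypersurfaces $X_i$, that $X_1$ and $X_2$ meet transversely along a
submanifold $C$, and that $\nabla s_i$ be complex linear along $X_i$. The
{\em smooth fiber} $X_\epsilon$ is the part of $\{s_1s_2=\epsilon\}$ lying in
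a small neighborhood of $X_1\cup X_2$, for small $\epsilon>0$.
\end{definition}

Every sum is the smooth fiber of a {\em standard} degeneration, in which the
symplectic normal bundles $\nu_i\subset TX_i$ of $C$ are orthogonal to each
other and $J$ is compatible; see \cite[\S 2]{IP} or \cite{TMZ}. The map
$\kappa$ is induced by the retraction of a neighborhood onto $X_1\cup X_2$.
Conversely:

\begin{lemma}
The smooth fiber of any degeneration is symplectic and deformation equivalent
to a sum $X_1\#_CX_2$, compatibly with the maps to $X_1\cup X_2$ up to
homotopy.
\end{lemma}

\proof
We have $d(s_1s_2)=s_1\nabla s_2+s_2\nabla s_1$. Hence, as $\epsilon\to0$,
the tangent spaces of $X_\epsilon$ accumulate only at those of $X_1$ and
$X_2$ and at hyperplanes $TC\oplus\ell$, where $\ell$ is a complex line in
$\nu_1\oplus\nu_2\cong T\X/TC$. These limits are $J$-invariant, so
$X_\epsilon$ is symplectic.

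Let $(\X',\Omega',s_1',s_2')$ be the standard degeneration built from $X_1$,
$X_2$ and the pairing $\nabla s_1\cdot\nabla s_2$ of their normal bundles.
Identify the line bundles of $\X$ and $\X'$ over $C$ so that
$\nabla s_i'=\nabla s_i$. Extend this identification over $X_1\cup X_2$ so
that $|s_2'-s_2|\le\frac12|s_2|$ on $X_1$ and $|s_1'-s_1|\le\frac12|s_1|$ on
$X_2$. Using tubular neighborhoods, we can then identify $\X$ with $\X'$ near
$X_1\cup X_2$ so that $\nabla s_i'=\nabla s_i$ along $X_i$. Linear
interpolation between $(s_1,s_2)$ and $(s_1',s_2')$ gives an isotopy of the
smooth fibers, during which the set of limiting tangent spaces does not
change.

The forms $\Omega$ and $\Omega'$ agree on $TX_1$ and on $TX_2$. On a
hyperplane $TC\oplus\ell$ they agree on $TC$, make $\ell$ orthogonal to $TC$,
and are both positive on $\ell$. So all their convex combinations are
non-degenerate on the limiting spaces, and therefore on the fibers for small
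$\epsilon$.
\endproof

Two kinds of sums will be used repeatedly. First, if $S\subset B$ is a
symplectic submanifold with normal bundle $\nu$, then cutting along a small
sphere bundle \cite{Le} gives
\begin{equation}\label{cut}
B\simeq\tilde B\,\#_{\PP(\nu)}\,\PP(\nu\oplus\C),
\end{equation}
where $\tilde B$ is the blow-up of $B$ along $S$. If $S$ is a hypersurface
then $\tilde B\simeq B$. The blow-down and the projection to $S$ define a map
$\tilde B\cup\PP(\nu\oplus\C)\to B$, whose composition with $\kappa$ is
homotopic to the identity.

Second, let $B\simeq B_1\#_CB_2$, let $Y_0$ be a bundle of varieties over
$B_1\cup_CB_2$, and let $Y_i=Y_0|_{B_i}$. Then
\begin{equation}\label{bund}
\kappa^*Y_0\simeq Y_1\,\#_{Y_0|_C}\,Y_2.
\end{equation}
Indeed, $Y_0$ extends over a degeneration of $B$, and its total space, with
the form $\pi^*\Omega+\delta\theta$, is again a degeneration. This form stays
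non-degenerate on the smooth fiber when $\delta$ is decreased, so it lies in
the expected deformation class, and Lemma 1 applies.

Finally we recall Donaldson's construction. Let $(Z,\omega)$ be a symplectic
manifold with $\frac1{2\pi}[\omega]$ integral. Choose a compatible
almost-complex structure $J$, with metric $g$, and a Hermitian line bundle
$L$ of curvature $-i\omega$. All norms and distances will be measured with
$g_k=kg$. Given a Hermitian bundle $V$ with connection, sections $\tau_k$ of
$V\otimes L^k$ are {\em asymptotically holomorphic} if they are bounded in
$C^2$ and $\dbar\tau_k=O(k^{-1/2})$ in $C^1$. They are {\em uniformly
transverse} if, for some $\eta>0$, $\nabla\tau_k$ has a right inverse of norm
at most $\eta^{-1}$ wherever $|\tau_k|<\eta$.

\begin{theorem}[Donaldson \cite{D1}, Auroux \cite{A1}]
For large $k$ there exist asymptotically holomorphic, uniformly transverse
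sections of $V\otimes L^k$. Their zero sets are symplectic, with tangent
spaces within $O(k^{-1/2})$ of being $J$-invariant. The zero sets of two such
sequences, possibly for different compatible structures $J$, are isotopic
through symplectic submanifolds for all large $k$.
\end{theorem}

When $V$ is a line bundle we call these zero sets {\em Donaldson
hypersurfaces}. It follows that the classes of symplectic hypersurfaces
generate $H^2(Z,\Z)$. This is true for any symplectic form $\omega$: apply
the theorem to a multiple of a rational form so close to $\omega$ that one of
its compatible structures is tamed by $\omega$.

\section{The hypersurface argument}

We keep the above notation, and let $N=\dim Z\ge2$. The result of this
section is the following.

\begin{proposition}
Let $D\subset Z$ be any symplectic hypersurface, and let $A$ be a line
bundle. For large $k$ there are Donaldson hypersurfaces $R$ for
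$A\otimes L^k$ and $T$ for $\cO(D)\otimes A\otimes L^k$, and a symplectic
manifold $\tilde R$, such that
$$T\simeq D\,\#\,\tilde R,\qquad R\simeq\tilde R\,\#\,P.$$
Here $P$ is a bundle of varieties with fiber $\CP^2$ over a (possibly empty)
submanifold of $Z$. Up to homotopy, the inclusions of $T$ and $R$ into $Z$
factor through the collapsing maps, via the inclusion of $D$, a map
$\tilde R\to Z$, and the projection of $P$.
\end{proposition}

The geometry is that of the three-divisor relation in \cite{LP}; for
degenerations of Donaldson's sections into products in real dimension four,
see \cite{AK2}. We need two lemmas.

For a section $\tau$ of a line bundle $A\otimes L^k$, let
$j\tau=(\tau,\partial\tau)$ be its 1-jet, a section of a bundle $\J$ of rank
$N+1$. Uniform transversality of asymptotically holomorphic sections amounts
to a uniform lower bound on $|j\tau|$.

\begin{definition}
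A {\em constraint} consists of an integer $d\ge0$ and, for every $k$, of a
compact set $\Sigma_k\subset Z\times\R$ and complex affine subspaces
$W_y\subset\J_x$ of codimension $d+1$, for $y=(x,\lambda)\in\Sigma_k$. We
require the following, with constants independent of $k$.

$(i)$ For $0<\epsilon<1$, the part of $\Sigma_k$ over any unit ball is
covered by $O(\epsilon^{-2d-1})$ sets of diameter $\epsilon$.

$(ii)$ The function $y\mapsto\dist(j\tau(x),W_y)$ is Lipschitz, with a
constant depending only on a $C^2$ bound for $\tau$.
\end{definition}

\begin{lemma}
Given finitely many constraints, asymptotically holomorphic sections
$\tau_k^0$ and $\delta>0$, there exist $\eta>0$ and asymptotically
holomorphic sections $\tau_k$ such that, for large $k$, we have
$|j\tau_k-j\tau_k^0|\le\delta$ everywhere and
$\dist(j\tau_k(x),W_y)\ge\eta$ on each $\Sigma_k$. The manifold $Z$ need not
be closed, provided that the constraints lie over a fixed compact set.
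\end{lemma}

\proof
Near any point $z$, multiply Donaldson's peak section by $1$ and by the $N$
approximately holomorphic coordinates. This gives asymptotically holomorphic
sections $\sigma_{z,0},\dots,\sigma_{z,N}$, all of whose defining estimates
carry a Gaussian factor in the distance to $z$. Their 1-jets form a uniformly
independent frame of $\J$ on a ball of fixed radius $r_0$ around $z$ (see
\cite[Proposition 11]{D1} and \cite[Lemmas 1 and 2, Remark 2]{A2}). Let $z$
range over a maximal $r_0$-separated subset of the compact set under
consideration, and put
$$\tau=\tau^0+\delta'\sum_{z,i}\xi_{z,i}\,\sigma_{z,i},$$
where the $\xi_{z,i}$ are independent random variables, uniform in the unit
disc. For a small fixed $\delta'$, every outcome is asymptotically
holomorphic with uniform bounds and satisfies $|j\tau-j\tau^0|\le\delta$. Let
$K$ be the resulting Lipschitz constant in $(ii)$.

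Fix a small $\epsilon>0$. Partition each $\Sigma_k$ according to the nearest
point $z$, and choose in each part an $\epsilon$-dense set of
$O(\epsilon^{-2d-1})$ test points. Let $\tau_z$ be obtained from $\tau$ by
keeping only the random terms centered within distance $\log(1/\epsilon)$ of
$z$. By Gaussian decay, $|j\t-j\tau_z|\le\epsilon$ at the test points
attached to $z$. Let $\mathcal B_z$ be the event that
$\dist(j\tau_z(x),W_y)\le(K+2)\epsilon$ for one of these points.

Conditioning on all variables except $\xi_{z,0},\dots,\xi_{z,N}$, we see that
each test point contributes a probability $O(\epsilon^{2d+2})$. So
$\mathcal B_z$ has probability $O(\epsilon)$. Moreover $\mathcal B_z$ is
independent of the collection of all other events, with
$O(\log(1/\epsilon)^{2N})$ exceptions. The Lov\'asz local lemma \cite{AS}
states that events of probability at most $q$, each independent of the
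collection of all but $m$ of the others, can be avoided simultaneously if
$e\,q\,(m+1)\le1$. This condition holds for a small $\epsilon$ independent of
$k$. For an outcome avoiding all the $\mathcal B_z$, the conclusion holds with
$\eta=\epsilon$.
\endproof

The basic example of a constraint is the following. Let $Y$ be a compact
submanifold of dimension $d$, cut out by sections whose derivatives are
uniformly independent and approximately complex linear along $Y$, with
bounded second derivatives. Take $\Sigma_k=Y\times\{0\}$, and let $W_x$
consist of the jets $(0,\alpha)$ with $\alpha$ in the span of the
$(1,0)$-parts of these derivatives. We refer to the conclusion of Lemma 2 for
this constraint as {\em uniform transversality on $Y$}.

\begin{lemma}
Let $\sigma_1,\sigma_2,\sigma_3$ be sections of Hermitian line bundles with
connections, and suppose that $\Gamma=\{\sigma_1\sigma_2=0\}$ is compact.
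Assume that at each point of $\Gamma$, for those $i$ such that $\sigma_i$
vanishes, we have $|\dbar\sigma_i|\le\delta$, and the forms
$\partial\sigma_i$ are jointly surjective with a right inverse of norm at
most $K$. If $K\delta$ is small, then near $\Gamma$ there exist an
almost-complex structure $J'=J+O(K\delta)$ and complex 1-forms $\alpha_i$,
with $\alpha_3=\alpha_1+\alpha_2$, such that each
$\nabla\sigma_i+\alpha_i\sigma_i$ is complex linear for $J'$.
\end{lemma}

\proof
Consider the linear system
$$\partial\sigma_i\circ\Xi-\alpha_i\sigma_i=\dbar\sigma_i\qquad(i=1,2,3)$$
in the unknowns $\alpha_1$, $\alpha_2$ and $\Xi\in\mathrm{End}_\R(TZ)$. At a
point of $\Gamma$ at most two of the $\sigma_i$ are non-zero, and the
corresponding equations can be solved for $\alpha_1,\alpha_2$ whatever $\Xi$
is. The remaining equations can be solved with $|\Xi|=O(K\delta)$. The system
is thus surjective at this point, and has a smooth solution nearby with the
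same bound on $\Xi$. Patch these solutions by a partition of unity. Then
$\nabla\sigma_i+\alpha_i\sigma_i=\partial\sigma_i\circ(1+\Xi)$, and we take
$J'=(1+\Xi)^{-1}J(1+\Xi)$.
\endproof

\proof[Proof of Proposition 1]
Choose $J$ so that $D$ is holomorphic. Let $s$ be a section of $\cO(D)$
vanishing transversely along $D$, with $\dbar s=0$ along $D$. These data do
not depend on $k$. Setting $\rho=(|s|^2+k^{-1})^{1/2}$, we have in the metric
$g_k$
$$|js|\asymp\rho,\qquad|\nabla\nabla s|+|\nabla\rho|=O(\rho),\qquad
|\dbar s|=O(k^{-1/2}|s|),$$
where $\asymp$ means that the ratio is bounded above and below independently
of $k$. By Lemma 2 we can choose a section $t$ of $A\otimes L^k$ which is
uniformly transverse on $Z$ and on $D$. Let $R=t^{-1}(0)$ and $C=D\cap R$. We
are going to find $\tau$ such that all the hypersurfaces
$$Z_\epsilon=\{st+\epsilon\tau=0\},\quad\epsilon>0,\qquad
Z_\infty=T=\{\tau=0\}$$
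are symplectic, and then examine the limit $\epsilon\to0$.

\smallskip
{\em Step 1: the isotopy.} The section
$b=j(st)/\rho=(st,\,s\,\partial t+t\,\partial s)/\rho$ is bounded and
Lipschitz. Near $C$ the forms $\partial s/\rho$ and $\partial t$ are
uniformly independent, so $|b|\asymp|s|/\rho+|t|$ there. At distance at least
$r>0$ from $C$, the quantities $|s|/\rho$ and $|t|$ are not both small,
because $t$ is uniformly transverse on $D$. If neither is small, the first
component of $b$ is bounded below. If only one is small, then one term
dominates in the second component, since $|js|/\rho$ and $|jt|$ are bounded
below. Hence $|b|\ge c(r)>0$ at such points. In particular
\begin{equation}\label{sb}
|s|=O(\rho\,|b|)\quad\text{everywhere}.
\end{equation}

By Lemma 2, choose a section $\tau^0$ of $\cO(D)\otimes A\otimes L^k$ which
is uniformly transverse on $D$, on $R$ and on $C$. Near $C$, let
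$W_x\subset\J_x$ be the span of $(0,\partial s)$ and $(0,\partial t)$. There
are constants $\eta_0,r>0$ such that the distances in the three constraints
are at least $2\eta_0$, and $\dist(j\tau^0,W_x)\ge2\eta_0$ throughout the
$r$-neighborhood of $C$. Let $K$ be a bound for $|j\tau^0|+\eta_0$. In this
neighborhood $\dist(b,W_x)\le|st|/\rho=O(r|b|)$, so after decreasing $r$ we
have $\dist(b,W_x)\le\eta_0|b|/4K$.

Now apply Lemma 2 again, with $\delta=\eta_0$, to the constraint given by
$d=N$, $\Sigma_k=Z\times[0,2K/c(r)]$ and $W_{(x,\lambda)}=\{-\lambda b(x)\}$.
The resulting section $\tau$ is uniformly transverse on $Z$ (take
$\lambda=0$), and still on $D$, $R$ and $C$. We claim that, for some uniform
$\eta>0$,
\begin{equation}\label{ray}
|j\tau+\lambda b|\ge\eta\,(1+\lambda|b|)\qquad\text{for all }\lambda\ge0.
\end{equation}
If $\lambda|b|\ge2K$, the left-hand side is at least $\frac12\lambda|b|$.
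Suppose that $\lambda|b|\le2K$. In the $r$-neighborhood of $C$, the distance
from $j\tau+\lambda b$ to $W_x$ is at least $\eta_0/2$. Outside it we have
$\lambda\le2K/c(r)$, and the last constraint applies. This proves
\eqref{ray}.

Taking $\lambda=\rho(x)/\epsilon$ and using \eqref{sb}, we obtain
$|j(st+\epsilon\tau)|\ge\eta'(\epsilon+|s|)$ with $\eta'>0$ uniform. On the
other hand $|\dbar(st+\epsilon\tau)|=O(k^{-1/2}(\epsilon+|s|))$. So for large
$k$ the $(1,0)$-part of the derivative dominates along every $Z_\epsilon$.
These hypersurfaces are therefore symplectic \cite[Proposition 3]{D1}, and
$Z_\epsilon\simeq T$ for all $\epsilon>0$.

\smallskip
{\em Step 2: the degeneration.} Fix a large $k$, and apply Lemma 3 to
$k^{1/2}s$, $t$ and $\tau$. On a neighborhood $U$ of $D\cup R$ we obtain a
tame structure $J'$, and $\dbar$-operators on $\cO(D)$, $\cO(R)$ and their
product $\cO(T)$, for which $s$, $t$ and $\tau$ are exactly holomorphic.
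These operators induce fibred structures on the projective bundles below. Let
$$\X\subset\PP\bigl(\cO(T)\oplus\cO(D)\bigr)|_U\times\C$$
be defined, in the coordinates $([u:v],\epsilon)$ and for small $|\epsilon|$,
by
$$su+\tau v=0,\qquad tv-\epsilon u=0.$$
Recall that $D$, $R$ and $T$ are mutually transverse, and let
$S=D\cap R\cap T$. In the chart $u=1$ we can eliminate $\epsilon=tv$, leaving
the equation $s+\tau v=0$. In the chart $v=1$ the equations are $su+\tau=0$
and $t=\epsilon u$. One sees in these charts that $\X$ is cut out
transversely near $\epsilon=0$. So it is a holomorphic, and hence symplectic,
submanifold. One also sees that $s_1=v$ and $s_2=t/u=\epsilon/v$ are
holomorphic sections which vanish transversely, on transverse hypersurfaces.
Since $s_1s_2=\epsilon$, they make $\X$ a degeneration. Its components are
$$\{v=s=\epsilon=0\}\cong D,\qquad\tilde R=\{t=\epsilon=0,\ su+\tau v=0\}.$$
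For small $\epsilon\ne0$ the fiber projects biholomorphically onto
$Z_\epsilon$. By Lemma 1, $T\simeq D\#\tilde R$.

Finally, let $V=(\cO(D)\oplus\cO(T))|_R$, and consider
$$\{(\ell,\epsilon)\in\PP(V\oplus\C)\times\C\ :\ (s,\tau,\epsilon)\in\ell\}.$$
This is a holomorphic submanifold, because $(s,\tau)$ is transverse to zero
on $R$. It is a degeneration, with $s_1$ the last homogeneous coordinate and
$s_2=(s,\tau,\epsilon)$ viewed as a section of the tautological bundle. The
smooth fiber is $R$, and the components are $\tilde R$ and
$P=\PP(V\oplus\C)|_S$. Both degenerations project to $Z$, which gives the
last assertion.
\endproof

\section{The higher-codimension result}

We begin by showing that bundles can be untwisted, at the cost of bundles
over smaller bases.

\begin{lemma}
Let $Y\to B$ be a bundle of varieties with fiber $F$, and let $V$ be a list of
equivariant bundles over $Y$. Then $[Y,V]-[B\times F,V|_F]$ is an integer
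combination of bundles of varieties, with equivariant bundles, over bases of
dimension less than $\dim B$.
\end{lemma}

\proof
Write $\equiv$ for equality modulo such combinations. The principal bundle
$\cP$ amounts to a list of vector bundles over $B$.

Consider a decomposition \eqref{cut}, and pull $\cP$ back to both pieces. The
part of $Y$ over $\PP(\nu\oplus\C)$ and the correction term in \eqref{rel}
are bundles of varieties over $S$. So by \eqref{bund} the class of $Y$ is
unchanged, modulo $\equiv$, by pull-back to a blow-up of $B$.

Let $E$ be one of the bundles defining $\cP$, of rank at least 2. Take for
$S$ the zero set of a section of $E\otimes L^k$ given by Theorem 3. Its
derivative along $S$ is nearly complex linear, so we can deform the section,
keeping its zero set, until it is complex linear on the fibers of a tubular
neighborhood. The line that it spans then extends over $\tilde B$, and the
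pull-back of $E$ splits off a line bundle. Repeating this, we reach an
iterated blow-up $B'$ over which $\cP$ is given by line bundles
$L_1,\dots,L_l$.

Now use \eqref{cut} for a hypersurface $D\subset B'$. Let $D_0$ be the
section of $\PP(\nu\oplus\C)$ disjoint from the gluing locus. Put the line
bundle $L_1\otimes\cO(-D)$ on the first piece, and its restriction to $D$,
pulled back and multiplied by $\cO(D_0)$, on the second. These agree on the
gluing locus, and their pull-back by $\kappa$ is $L_1$. Pull back the other
$L_i$ as before. The part of $Y$ over the second piece is a bundle of
varieties over $D$, whose fiber is the $F$-bundle over $\CP^1$ associated to
$\cO(1)$ through the first circle factor. So, modulo $\equiv$, we may
multiply $L_1$ by $\cO(\pm D)$. Since hypersurfaces generate $H^2(B',\Z)$, we
can make all the $L_i$ trivial. Thus $Y\equiv B'\times F\equiv B\times F$.
The equivariant bundles are carried along at each step.
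\endproof

Let $Q_n$ be the quotient of $\cS_n$ by the classes of projective manifolds.
Our goal is to show that $Q_n=0$, which is clear for $n\le1$. {\em We now fix
$n\ge2$, and assume that $Q_m=0$ for $m<n$.} Write $Q=Q_n$, and let $\Phi(X)$
be the class of $X$ in $Q$.

If $Y$ is a bundle of varieties of dimension $n$ whose fibers have positive
dimension, then $\Phi(Y)=0$. Indeed, repeated use of Lemma 4 reduces us to
products $B\times F$ with $\dim B<n$. Since multiplication by $F$ respects
\eqref{rel}, the induction hypothesis allows us to take $B$ projective. In
particular $\Phi(P_C)=0$, so $\Phi$ is additive under sums. We now extend
$\Phi$ to complete intersections of arbitrary cohomology classes.

\begin{proposition}
To each symplectic manifold $Z$ of dimension $n+c$, $c\ge0$, and each list
$a=(a_1,\dots,a_c)$ of classes in $H^2(Z,\Z)$, one can assign an element
$\langle Z;a\rangle\in Q$. It is invariant under deformation equivalence, is
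equal to $\Phi(Z)$ if $c=0$, and has the following properties.

{\rm (a)} It is additive in each $a_i$.

{\rm (b)} $\langle Z;[D],a_2,\dots,a_c\rangle=\langle D;a_2,\dots,a_c\rangle$
for every symplectic hypersurface $D\subset Z$.

{\rm (c)} $\langle X_1\#_CX_2;\kappa^*a\rangle=\langle X_1;a\rangle+\langle
X_2;a\rangle$ for classes $a_i\in H^2(X_1\cup_CX_2,\Z)$.

{\rm (d)} $\langle Y;a\rangle=0$ if $Y$ is a bundle of varieties with fibers
of positive dimension and all the $a_i$ come from the base.
\end{proposition}

\proof
The case $c=0$ has just been treated, and we argue by induction on $c$. Fix
$Z$ and $a_2,\dots,a_c$. For a symplectic hypersurface $D$, put
$\Psi(D)=\langle D;a_2,\dots,a_c\rangle$. We claim that $\Psi(D)$ is given by
a homomorphism $H^2(Z,\Z)\to Q$ evaluated on $[D]$.

Suppose that $\sum[D_i]=\sum[D_j']$. Perturb and rescale $\omega$ so that
$\frac1{2\pi}[\omega]$ is integral and these finitely many hypersurfaces
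remain symplectic. For $h\in H^2(Z,\Z)$ and large $k$, let $\psi_k(h)$ be the
value of $\Psi$ on a Donaldson hypersurface of class $h+k\,c_1(L)$. By
Theorem 3 the choices made do not matter for large $k$. Proposition 1,
together with (c) and (d) for $c-1$ classes, gives
$$\psi_k(h+[D])=\Psi(D)+\psi_k(h)$$
for each of our hypersurfaces $D$, each $h$, and all large $k$. Therefore
$$\textstyle\sum\Psi(D_i)=\psi_k(\sum[D_i])-\psi_k(0)=\sum\Psi(D_j').$$
As hypersurfaces generate $H^2(Z,\Z)$, the claim follows. We define
$\langle Z;a\rangle$ as the value of this homomorphism on $a_1$.

Properties (a) and (b) are now immediate. A hypersurface that is symplectic
for one form is symplectic for nearby forms, so $\langle Z;a\rangle$ is
locally constant under deformation. For (d), write $a_1$ as a combination of
preimages of hypersurfaces of the base, and use (b) and induction.

It remains to prove (c). Realize the sum by a standard degeneration
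$(\X,\Omega)$ which retracts onto $X_1\cup X_2$, and extend the $a_i$ to
$\X$. Any class in $H^2(\X,\R)$ has a representative which, near $C$, is
pulled back by a projection onto $C$ with fibers tangent to
$\nu_1\oplus\nu_2$. Adding a small form of this kind and rescaling, we can
make $\frac1{2\pi}[\Omega]$ integral while keeping $\nu_1$ and $\nu_2$
orthogonal. So $J$ can still be chosen compatible.

Given a line bundle $A$ over $\X$, Lemma 2 provides a section $\tau$ of
$A\otimes L^k$ which is uniformly transverse on $X_1$, $X_2$ and $C$. By
Lemma 3, applied to $k^{1/2}s_1$, $k^{1/2}s_2$ and $\tau$, the hypersurface
$H=\tau^{-1}(0)$ is itself a degeneration near $X_1\cup X_2$. Hence
$$H\cap X_\epsilon\simeq(H\cap X_1)\,\#\,(H\cap X_2).$$
By (b) and induction, (c) holds when $a_1=[H]$. Since every class in
$H^2(\X,\Z)$ is a difference of two such classes, (c) follows from (a).
\endproof

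\begin{lemma}
Let $Y\to B$ be a bundle of varieties with fiber $F$, where $\dim Y=n+c$ and
$\dim B\le n$. Let $a_1,\dots,a_c$ be first Chern classes of equivariant line
bundles. Then $\langle Y;a\rangle=0$ if $\dim B<n$, and
$$\langle Y;a\rangle=\Bigl(\int_Fa_1\cdots a_c\Bigr)\,\Phi(B)\qquad
\text{if }\dim B=n.$$
\end{lemma}

\proof
By (c) and (d), the symbol $\langle\,\cdot\,;\cdot\,\rangle$ defines a
homomorphism on $\cS_{n+c,(1,\dots,1)}$. By Lemma 4 and induction on
$\dim B$, we may assume that $Y=B\times F$ and that the $a_i$ come from
holomorphic line bundles over $F$. By (a) we may take these to be very ample.
Then (b) gives $\langle Y;a\rangle=\Phi(B\times F')$, where $F'\subset F$ is
a smooth complete intersection of dimension $n-\dim B$. This vanishes unless
$\dim B=n$, in which case $F'$ consists of $\int_Fa_1\cdots a_c$ points.
\endproof

\section{The comparison with projective manifolds}

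We keep the induction hypothesis of \S 4. Let $X$ be a connected symplectic
manifold of dimension $n$.

\begin{proposition}
We have $n!\,\Phi(X)=0$.
\end{proposition}

\proof
After deforming and rescaling its form, $X$ embeds symplectically in
$Z=\CP^{2n+1}$ (\cite[\S 3.4.2]{Gr}, \cite{MPS}). Let $\nu$ be the normal
bundle, of rank $c=n+1$. By \eqref{cut}, $Z\simeq\tilde Z\#P$ with
$P=\PP(\nu\oplus\C)$. Collapsing $\tilde Z$ maps $\tilde Z\cup P$ to the Thom
space of $\nu$. Let $V$ be a vector bundle over $\tilde Z\cup P$ whose class
in K-theory is the pull-back of the Thom class, up to a trivial bundle. After
adding trivial summands to $V$, we may assume the following three properties.

First, $V|_{\tilde Z}$ is trivial.

Second, $\kappa^*V$ is isomorphic to a holomorphic bundle over $\CP^{2n+1}$.
Indeed, the K-theory of projective space is generated by the bundles
$\cO(-i)$, $i\ge0$. Each of these is a holomorphic subbundle of a trivial
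bundle, so its negative is also stably holomorphic.

Third, $V|_P$ is equivariant for the bundle of varieties $P\to X$, with a
suitably enlarged structure group. Indeed, the Thom class restricts to
$\sum(-1)^i\Lambda^i\nu^*\otimes\cO(-i)$. Each term is an equivariant
subbundle of $\Lambda^i\nu^*\otimes\mathrm{Sym}^i(\nu\oplus\C)$, which comes
from $X$. So its negative is stably the sum of the equivariant quotient bundle
and a bundle pulled back from $X$.

Let $r$ be the rank of $V$, and let $\xi$ be the hyperplane class of
$\PP(V)$. Let $a$ be the list consisting of $c+r-1$ copies of $\xi$. By
\eqref{bund} and (c),
$$\langle\PP(\kappa^*V);a\rangle=\langle\tilde Z\times\CP^{r-1};a\rangle+
\langle\PP(V|_P);a\rangle.$$
The left-hand side is zero by Lemma 5, applied to a projective manifold viewed
as a bundle over a point. The first term on the right is zero too: after
cutting by $r-1$ hyperplanes it becomes $\langle\tilde Z;0,\dots,0\rangle$.

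In the last term, $\PP(V|_P)$ is a bundle of varieties over $X$. Its fiber is
$\PP(V_0)$, where $V_0$ is a holomorphic bundle over $\CP^c$ whose class is
stably that of the structure sheaf of a point. The total Chern class of $V_0$
is therefore $1\pm(c-1)!\,[\mathrm{pt}]$, and so
$\int_{\PP(V_0)}\xi^{c+r-1}=\pm(c-1)!$. By Lemma 5 the last term is
$\pm n!\,\Phi(X)$.
\endproof

\begin{proposition}
For every prime $p$, we have $\Phi(X)\in pQ$.
\end{proposition}

\proof
The group $\Z_p=\Z/p\Z$ permutes the factors of $X^p$ cyclically, and acts
freely away from the diagonal $X$. The normal bundle of the diagonal is
associated to the unitary frame bundle $\cP$ of $TX$ through the
representation
$$\C^m=\bigoplus_{i=1}^{p-1}\C^n\otimes\chi^i,\qquad m=n(p-1)\ge2,$$
of $U(n)\times\Z_p$, where $\chi$ is a non-trivial character.

Let $U\to\C^m/\Z_p$ be a canonical resolution of the isolated singularity
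\cite[Chapter 3]{Ko}. It is projective and $GL_n(\C)$-equivariant, and is an
isomorphism away from the origin. The fiber over the origin is a union of
smooth invariant projective hypersurfaces $E_i$, some combination of which is
relatively ample. Replacing a neighborhood of the diagonal in $X^p/\Z_p$ by
the corresponding part of $\cP\times_{U(n)}U$, we obtain a closed manifold
$M$ of dimension $n+m$.

This manifold is symplectic (compare \cite{MR}). To see this, let $\varphi$
be a convex non-decreasing function of $|z|^2$ which is constant near the
origin and equal to $|z|^2$ plus a constant outside a ball. The associated
$(1,1)$-form on $U$ is semipositive, and positive outside a compact set. The
relatively ample combination of the $E_i$ has an invariant metric whose
curvature is positive on this compact set, and for which the canonical
meromorphic section has unit norm outside a larger one. Adding a small
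multiple of this curvature gives an invariant K\"ahler form on $U$. Both the
form and its moment map are standard outside a compact set. By a dilation we
can make this set, and the moment map on it, as small as we like. The
associated coupling form on $\cP\times_{U(n)}U$ is then non-degenerate near
the exceptional locus. By the equivariant symplectic neighborhood theorem, it
glues to the form of $X^p/\Z_p$. The bundles of varieties
$Y_i=\cP\times_{U(n)}E_i$ are symplectic hypersurfaces in $M$.

The character $\chi$ defines a flat line bundle of order $p$ over
$M-\bigcup Y_i$. Over $U-\bigcup E_i$ this bundle has an equivariant
holomorphic extension to $U$: pull back the module of functions on $\C^m$
transforming by the appropriate character, and take the reflexive hull. The
$p$-th power of the extension is canonically trivial away from the $E_i$, so
it is equivariantly isomorphic to $\cO(\sum e_iE_i)$ for some integers $e_i$.
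We thus obtain a class $x\in H^2(M,\Z)$ with $px=\sum e_i[Y_i]$. By (a), (b)
and Lemma 5,
$$p\,\langle M;x,\dots,x\rangle=\sum e_i\,\langle Y_i;x,\dots,x\rangle
=u\,\Phi(X),\qquad u=\sum e_i\int_{E_i}x^{m-1}.$$
It now suffices to show that $u$ is prime to $p$.

Let $U_1\subset U$ be the part over the unit ball. Its boundary is the lens
space $\Lambda=S^{2m-1}/\Z_p$, and $x|_\Lambda$ generates
$H^2(\Lambda,\Z)=\Z_p$. The class $e\in H^2(U_1,\Lambda;\Z)$ dual to
$\sum e_iE_i$ is a lift of $px$. So it is represented by a cocycle
$p\zeta-d\upsilon$ vanishing on $\Lambda$, where $\zeta$ represents $x$ and
$\upsilon$ is an integral 1-cochain. Modulo $p$, the restriction of
$\upsilon$ to $\Lambda$ defines a class $y\in H^1(\Lambda,\Z_p)$ whose
Bockstein is $x|_\Lambda$, and $e$ is the coboundary of $-y$. Hence
$$u=(e\,x^{m-1})[U_1,\Lambda]\equiv\pm(y\,x^{m-1})[\Lambda]\pmod p.$$
This is non-zero, because $y\,x^{m-1}$ generates the top cohomology of the
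lens space modulo $p$.
\endproof

\proof[Proof of Theorem 1]
By Proposition 4 we have $Q=n!\,Q$, and by Proposition 3 we have $n!\,Q=0$.
This completes the induction: $\cS_n$ is generated by projective manifolds
for every $n$.

Next, Chern numbers satisfy \eqref{rel}. It suffices to check this for a
multiplicative characteristic class $f$, with series $q(x)=1+\cdots$. In a
degeneration let $x=c_1(\cO(X_1))=-c_1(\cO(X_2))$. Since $X_\epsilon$ is
homologous to $X_1+X_2$ and has trivial normal bundle,
$$f[X_\epsilon]-f[X_1]-f[X_2]=\int_{X_1}f(T\X)\Bigl(1-\frac1{q(x)}\Bigr)+
\int_{X_2}f(T\X)\Bigl(1-\frac1{q(-x)}\Bigr).$$
Both integrands are divisible by $x$, which restricts to $-[C]$ on $X_1$ and
to $[C]$ on $X_2$. So the right-hand side is an integral over $C$ depending
only on $TC$ and $\nu_1$. The decomposition $P_C\simeq P_C\#_CP_C$ given by
\eqref{cut} shows that it equals $-f[P_C]$. Since Chern numbers detect
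complex cobordism, we obtain a homomorphism $\cS_n\to MU_{2n}$.

Finally, let $\mathcal A_n$ be the group generated by complex projective
manifolds of dimension $n$ modulo double point relations. Such a relation is
the equality \eqref{rel} for a smooth fiber and a fiber $X_1\cup X_2$ of a
morphism from a projective manifold to $\CP^1$, where the $X_i$ are smooth
and transverse. By \cite[Theorem 1]{LP} and \cite{LM}, the natural map
$\mathcal A_n\to MU_{2n}$ is an isomorphism. By Lemma 1 it factors as
$\mathcal A_n\to\cS_n\to MU_{2n}$, and we have shown that the first arrow is
onto. So both arrows are isomorphisms.
\endproof

\proof[Proof of Theorem 2]
The mixed Chern numbers satisfy \eqref{rel}, by the same computation with an
additional factor from $V$. Conversely, a pair $(X,V)$ is a bundle of
varieties over $X$, with fiber a point, carrying an equivariant bundle. By
repeated use of Lemma 4 its class is a combination of pairs $(B\times F,V)$,
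where $V$ comes from a holomorphic bundle over a projective manifold $F$. By
Theorem 1 we may take $B$ projective. Hence $\cS_{n,r}$ is a quotient of the
group of projective manifolds with holomorphic bundles of rank $r$, modulo
double point relations. Lee and Pandharipande \cite{LeP} have shown that the
latter group is free abelian and that its elements are detected by the mixed
Chern numbers. The result follows.
\endproof

\begin{remark}\rm
Our equivalence relation allows deformations of the symplectic form, cuts as
well as sums, and an auxiliary manifold $M$ over which the proof gives no
control. For 4-manifolds the theorem of \cite{A4} is more precise on these
points. It would be interesting to know whether a statement of the same
precision holds in higher dimensions.
\end{remark}

\end{document}
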